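\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\title{{\bf Beltrami equation with measurable coefficient in several complex variables}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{teorema}{Theorem}
\newtheorem*{teor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{co}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\db}{\overline\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Be}{\mathcal B}
\newcommand{\Ca}{\mathsf C}
\DeclareMathOperator{\dv}{div}

\begin{document}
\maketitle

\begin{abstract}
We extend the measurable Riemann mapping theorem to $\C^n$ for coefficients of small norm. The system $\db f=\mu\,\partial f$, with $\mu$ a measurable matrix, has injective local solutions if and only if a weak Frobenius condition holds. No smoothness of $\mu$ is assumed. In particular we characterize the continuous almost complex structures that come from complex manifolds. The charts gain a full derivative in the H\"older scale and in the supercritical Sobolev and Besov scales.
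\end{abstract}

\section{Introduction}

Let $U\subset\C^n$ be open and let $\mu=(\mu_j^l)$ be a measurable $n\times n$ matrix on $U$ with $\|\mu\|_\infty<1$, in the operator norm. A function $f\in W^{1,2}_{\loc}$ is a solution of the Beltrami equation if
\begin{equation}\label{belt}
L_jf:=\db_jf-\sum_l\mu_j^l\,\partial_lf=0\quad\text{a.e.},\qquad j=1,\dots,n .
\end{equation}
We write $Lf=\sum_j L_jf\,d\bar z^j=\db f-\mu\,\partial f$. A \emph{chart} is a continuous injective map from an open subset of $U$ into $\C^n$ whose components are solutions. The solutions are the holomorphic functions of the almost complex structure whose $(1,0)$-forms and $(n,0)$-forms are spanned, respectively, by
$$
\alpha^l=dz^l+\sum_j\mu^l_j\,d\bar z^j\qquad\text{and}\qquad \Omega_\mu=\alpha^1\wedge\dots\wedge\alpha^n .
$$
After a linear change of variables, every continuous almost complex structure has this form near a given point, with $\mu$ vanishing at that point.

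For $n=1$ charts always exist, by the measurable Riemann mapping theorem, and every solution is a holomorphic function of a chart (see \cite[Chapter 5]{AIM}). Cruz, Mateu and Orobitg \cite{CMO} proved that solutions have derivatives locally in $A^s_{p,q}$ when $\mu\in A^s_{p,q}$ and $sp>2$. Here $A^s_{p,q}$ is a Besov or Triebel--Lizorkin space with $1<p,q<\infty$, and $s>0$ can be as small as one wishes. For later work in the plane see \cite{Pr,APS}.

For $n\ge2$ the system is overdetermined. The theorem of Newlander and Nirenberg \cite{NN} says that a smooth $\mu$ has charts exactly when its Nijenhuis tensor vanishes, that is,
\begin{equation}\label{nij}
L_i\mu^l_j=L_j\mu^l_i\qquad\text{for all }i,j,l .
\end{equation}
Nijenhuis and Woolf \cite{NW} and Malgrange \cite{Ma} proved this for $\mu\in\mathcal C^{1,s}$, and Webster \cite{We} gave another proof. The weakest hypothesis that we know of in the literature is due to Hill and Taylor (see also the account in \cite{Ya}).

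\begin{teor}[\cite{HT}]
Let an almost complex structure belong to $\mathcal C^r\cap W^{s,p}$, where $0<r<s$, $r+s>1$ and $sp>2n$. If its Nijenhuis tensor vanishes, then it has a chart near every point.
\end{teor}

On the H\"older scale this reaches all exponents above $1/2$. Below $1/2$ the products $\mu\,\partial\mu$ in \eqref{nij} have no meaning. The purpose of this paper is to solve \eqref{belt} with no smoothness at all, as in the plane. Two conditions will take the place of \eqref{nij}.

The first is the Frobenius condition for forms of top degree. Given $2n<p<\infty$, we say that the \emph{Frobenius condition} holds if near every point there are an $(n,0)$-form $\Omega=\rho\,\Omega_\mu$ and a $1$-form $\beta$ such that
\begin{equation}\label{frob}
d\Omega=\beta\wedge\Omega\quad\text{as distributions},\qquad |\Omega|,\ |\Omega|^{-1},\ |\beta|\in L^p .
\end{equation}
If $\mu\in W^{1,p}$, then \eqref{nij} is the same as \eqref{frob} with $\rho=1$. But \eqref{frob} makes sense for every bounded measurable structure and is invariant under bilipschitz maps. It holds, for instance, for a structure defined by a continuous closed $n$-form, which is how complex structures arise in \cite{Hi}.

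The second condition involves $\mu$ alone. Set $P=4n$. For a ball $B$, let $\|g\|_{W^{-1,P}(B)}$ be the infimum of $\|E\|_{L^P(B)}$ over all representations $g=\dv E$ in $B$, taken componentwise for forms. We say that $\mu$ is \emph{$\eta$-compatible} in an open set $V$ if
\begin{equation}\label{comp}
\|\db Lu\|_{W^{-1,P}(B)}\le\eta\,\|Lu\|_{L^P(2B)}
\end{equation}
for all smooth functions $u$ and all balls $B$ with $4B\subset V$. This is void for $n=1$. From now on $n\ge2$.

\begin{teorema}\label{T1}
Let $2n<p<\infty$. There are $\eta=\eta(n)>0$ and $\ep=\ep(n,p)>0$ such that, for every measurable $\mu$ on $U$ with $\|\mu\|_\infty\le\ep$, the following are equivalent.
\begin{enumerate}[(a)]
\item There is a chart near every point of $U$.
\item The Frobenius condition holds.
\item Every point of $U$ has a neighbourhood in which $\mu$ is $\eta$-compatible.
\end{enumerate}
In this case every chart and its inverse belong to $W^{1,p}_{\loc}$, and every solution is locally a holomorphic function of a chart. Thus the charts make $U$ a complex manifold.
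\end{teorema}

Products of planar mappings show that the charts need be neither Lipschitz nor quasiconformal. Their size, however, is uniform.

\begin{teorema}\label{T2}
Suppose that $\|\mu\|_\infty\le\ep$ and that the conditions of Theorem \ref{T1} hold in a neighbourhood of $\{|z|\le3\}$. Then there is a chart $F$ on $\{|z|<1/4\}$ with
\begin{equation}\label{unif}
\|F-z\|_{W^{1,P}}\le C\|\mu\|_\infty^{1/2},\qquad |x-y|\le C|F(x)-F(y)|^{1/2},
\end{equation}
where $C=C(n)$. Consequently the class of coefficients described in Theorem \ref{T1} is closed under convergence almost everywhere.
\end{teorema}

\textsc{Sketch of the proof.} The Frobenius condition gives a system in divergence form for $\rho\,Lu$. We show that $\log\rho$ has small BMO norm, and then the commutator theorem of \cite{CRW} removes the weight $\rho$ and leaves \eqref{comp}. By \eqref{comp}, an approximate chart can be corrected on very small balls until its error is negligible. We glue these corrections by solving a $\db$-equation in the image of the approximate chart. Since that map is not known to be injective, functions are carried to its image by integration against its Jacobian. Repeating this step on shrinking domains gives an exact chart. The use of a homotopy formula in a rapidly convergent iteration goes back to Webster \cite{We}. \qed
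\medskip

Continuous structures need no smallness assumption, and the theorem of \cite{CMO} extends to them for every order of smoothness.

\begin{teorema}\label{T3}
A continuous almost complex structure $J$ on an open subset of $\R^{2n}$ has a chart near every point if and only if it satisfies the Frobenius condition for some exponent larger than $2n$. Suppose this is so and that $J$ is locally in $X$, where $X=\mathcal C^s$ with $0<s<1$, or $X=A^s_{p,q}$ with $sp>2n$. Then the charts are $\mathcal C^1$ diffeomorphisms with first derivatives locally in $X$.
\end{teorema}

We give two geometric consequences.

\begin{co}\label{C1}
Let $J_i$ be smooth integrable complex structures on a closed manifold $M$ which converge uniformly to $J$. Then $(M,J)$ is a complex manifold. Along a subsequence there are diffeomorphisms $\Phi_i:M\to(M,J)$, tending uniformly to the identity, such that $(\Phi_i)_*J_i\to J$ in the $\mathcal C^\infty$ topology of $(M,J)$.
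\end{co}

\begin{co}\label{C2}
Let $\omega$ and $\Omega$ be continuous forms which at each point are linearly equivalent to the pair $\frac i2\sum dz^j\wedge d\bar z^j$, $dz^1\wedge\dots\wedge dz^n$. If both are closed as distributions, then in holomorphic charts they are smooth, and so define a Ricci flat K\"ahler metric.
\end{co}

For compactly supported coefficients, the passage from local charts to a principal solution works for every $k<1$. Let $\mathcal M(k,R)$ be the closure, under convergence almost everywhere, of the set of coefficients which are supported in $\{|z|\le R\}$, satisfy $\|\mu\|_\infty\le k$, and have a $W^{1,P}$ chart near every point. By Theorem \ref{T1}, continuous coefficients with the Frobenius condition have such charts. The Cauchy and Beurling transforms $\Ca$ and $\Be$ of $\C^n$ are defined in Section \ref{preli}.

\begin{teorema}\label{T4}
Let $k<1$ and $\mu\in\mathcal M(k,R)$. Then $F=z+\Ca(I-\mu\Be)^{-1}\mu$ solves \eqref{belt} and is a homeomorphism of $\C^n$, equal to the identity for $|z|>R$. On $\{|z|\le R\}$ both $F$ and $F^{-1}$ satisfy H\"older conditions which depend only on $n$, $k$ and $R$.
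\end{teorema}

Some restriction on the size of the structure is needed in Theorem \ref{T1}. At the end of the paper we give, for $n\ge3$, a bounded structure which satisfies the Frobenius condition and has no chart near the origin. We do not know whether (b) implies (a) for all measurable $\mu$ with $\|\mu\|_\infty<1$.

Section \ref{preli} collects the basic tools. In Section \ref{charts} we construct charts from \eqref{comp}, and in Section \ref{secfrob} we derive \eqref{comp} from \eqref{frob}. The theorems are proved in Sections \ref{p12} and \ref{p34}. Constants $C$ may change from line to line and, unless we say otherwise, depend only on $n$ and on the exponents involved.

\section{Preliminaries}\label{preli}

We write $B_r=B(0,r)$. To rescale $B(x,r)$ to $B_1$ means to replace $\mu$ by $\mu(x+r\,\cdot)$ and $u$ by $r^{-1}u(x+r\,\cdot)$. This preserves \eqref{belt} and \eqref{comp}. By density, \eqref{comp} extends to $u\in W^{1,P}(2B)$. Since $P=4n$, Morrey's inequality on a ball $B$ reads
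\begin{equation}\label{morrey}
|v(x)-v(y)|\le C|x-y|^{1/2}\|\nabla v\|_{L^P(B)} .
\end{equation}

Let $\Gamma$ be the fundamental solution of the Laplacian. The operator $\Box=\db\,\db^*+\db^*\db$ is a constant multiple of $\Delta$, and we invert it by convolution. Put $\Ca=\db^*\Box^{-1}$ and $\Be=\partial\,\Ca$. For a function $v$ and a $(0,1)$-form $a$ with compact support,
$$
v=\Ca\,\db v,\qquad \partial v=\Be\,\db v,\qquad a=\db\,\Ca a+\Ca\,\db a .
$$
The kernel of $\Ca$ is homogeneous of degree $1-2n$. The operator $\Be$ is a matrix of smooth Calder\'on--Zygmund convolution operators and has norm one on $L^2$. An analogous operator is used in \cite{LZ} for smooth deformations of compact K\"ahler manifolds.

\begin{lemma}\label{higher}
Let $2\le Q<\infty$ and let $\ep$ be small, depending on $n$ and $Q$. If $u\in W^{1,2}(B_2;\C^n)$ and $|\db u|\le\ep|\partial u|+g$, then
$$
\|u\|_{W^{1,Q}(B_1)}\le C\big(\|u\|_{L^2(B_2)}+\|g\|_{L^Q(B_2)}\big).
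$$
\end{lemma}

\begin{proof}
Write $\db u=\nu\,\partial u+g'$, where $\nu(x)$ is a linear map of norm at most $\ep$ and $|g'|\le g$. For a cutoff function $\chi$,
$$
(I-\nu\Be)\,\db(\chi u)=\chi g'+u\,\db\chi-\nu(u\,\partial\chi).
$$
The Neumann series of $I-\nu\Be$ converges in all $L^q$, $2\le q\le Q$. So $u\in L^q_{\loc}$ implies $u\in W^{1,q}_{\loc}$, with bounds. Finitely many applications of Sobolev's embedding finish the proof.
\end{proof}

\begin{lemma}\label{dbar}
\begin{enumerate}[(a)]
\item There is $b=b(n)$ with the following property. If $1/4\le t\le2$, $0<\delta<t$ and $\nu$ is a $(0,1)$-form in $\mathcal C^1(\overline B_t)$, then there is a function $g$ with
$$
\|g\|_{\mathcal C^1(B_{t-\delta})}\le C\delta^{-b}\|\nu\|_{\mathcal C^1(B_t)},\quad
\|\nu-\db g\|_{L^\infty(B_{t-\delta})}\le C\delta^{-b}\|\db\nu\|_{L^\infty(B_t)}.
$$
\item If $a$ is a $(0,1)$-form in $L^P(B_2)$, then there is a function $v$ with
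$$
\|v\|_{W^{1,P}(B_1)}\le C\|a\|_{L^P(B_2)},\qquad
\|a-\db v\|_{L^P(B_1)}\le C\|\db a\|_{W^{-1,P}(B_2)} .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is the classical homotopy formula $\nu=\db T_1\nu+T_2\db\nu$ on the ball, with $g=T_1\nu$ (see \cite{HL,We}). Each $T_i$ is the sum of a Bochner--Martinelli volume potential and an integral over the sphere. The kernel of the latter and its gradient are bounded by a negative power of the distance to the sphere.

(b) Take $\chi\in\mathcal C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$. On $B_{3/2}$,
$$
a=\db\,\Ca(\chi a)+\xi+h,\qquad \xi=\Ca(\chi\,\db a),\quad h=\Ca(\db\chi\wedge a).
$$
Let $A=\|\db a\|_{W^{-1,P}(B_2)}$. Calder\'on--Zygmund theory gives $\|\xi\|_{L^P(B_2)}\le CA$ and $\|\Ca(\chi a)\|_{W^{1,P}(B_2)}\le C\|a\|_P$. The form $h$ is harmonic in $B_{3/2}$, and $\|h\|_{\mathcal C^1(B_{4/3})}\le C\|a\|_P$. The form $\db h=\db a-\db\xi$ is also harmonic there and has norm at most $CA$ in $W^{-1,P}(B_{3/2})$. Hence $|\db h|\le CA$ on $B_{4/3}$. Apply (a) to $h$ and set $v=\Ca(\chi a)+g$.
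\end{proof}

Let $u$ and $F=(F^1,\dots,F^n)$ be in $W^{1,P}_{\loc}$. We have $du=\sum\partial_lu\,\alpha^l+Lu$, and a product of $n+1$ combinations of the $\alpha^l$ vanishes. Therefore
\begin{equation}\label{wedge}
|du\wedge dF^1\wedge\dots\wedge dF^n|\le C\big(|Lu||\nabla F|+|\nabla u||LF|\big)|\nabla F|^{n-1}.
\end{equation}
The real linear map $\sum\partial_lF\,\alpha^l$ has determinant $|\det\partial F|^2\det(I-\mu\bar\mu)\ge0$. Hence
\begin{equation}\label{jac}
\det DF\ge-C|LF||\nabla F|^{2n-1}.
\end{equation}
Finally, let $\gamma$ be a constant $(2n-1)$-form and let $\psi$ be a smooth function such that $\psi\circ F$ has compact support in the domain of $u$. By Stokes' theorem and approximation,
\begin{equation}\label{stokes}
\int u\,F^*(d\psi\wedge\gamma)=-\int\psi(F)\,du\wedge F^*\gamma .
\end{equation}
We denote by $\gamma_j$ the product of all the $dw^l$ and $d\bar w^l$ except $d\bar w^j$. Then $d\psi\wedge\gamma_j$ is $\db_j\psi$ times a constant multiple of the volume form.

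\begin{lemma}\label{inverse}
Let $F$ be a chart, $G=F^{-1}$ and $\rho=\det\partial F$.
\begin{enumerate}[(a)]
\item Suppose that $\|\mu\|_\infty<1$ and $F\in W^{1,P}_{\loc}$. Then $u\circ G$ is holomorphic for every solution $u\in W^{1,P}_{\loc}$. Moreover $G\in W^{1,2}_{\loc}$ and
\begin{equation}\label{inv}
\db_iG^l=-\sum_j\mu_j^l(G)\,\overline{\partial_iG^j}.
\end{equation}
\item Let $Q<\infty$. If $\|\mu\|_\infty$ is small, depending on $n$ and $Q$, then $F,G\in W^{1,Q}_{\loc}$ and $\rho,1/\rho\in L^Q_{\loc}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By invariance of domain, $F$ is a homeomorphism onto an open set. The area formula holds because $P>2n$, and $\det DF\approx|\rho|^2$. By \eqref{wedge} and \eqref{stokes} with $\gamma=\gamma_j$, we get $\int(u\circ G)\,\db_j\psi=0$ for all test functions $\psi$. So $u\circ G$ is holomorphic.

Each of the forms $\gamma=\gamma_j,\overline{\gamma_j}$ contains $dw^1\wedge\dots\wedge dw^n$ or its conjugate. Thus $|F^*\gamma|\le C|\rho||\nabla F|^{n-1}$. Now \eqref{stokes} with $u=z^l$ gives
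$$
\Big|\int G\,\nabla\psi\Big|\le C\int|\psi(F)|\,|\rho|\,|\nabla F|^{n-1}\le C'\|\psi\|_2
$$
for $\psi$ supported in a fixed compact set. Hence $G\in W^{1,2}_{\loc}$. Since $F^*\gamma=0$ where $\rho=0$, the same identity shows that $DG=(DF)^{-1}\circ G$ almost everywhere. Here we use that $F(\{\rho=0\})$ is a null set. As $dF=\sum\partial_lF\,\alpha^l$, the forms $G^*\alpha^l$ are of type $(1,0)$, which is \eqref{inv}.

(b) By Lemma \ref{higher}, first $F$ and then $G$ belong to $W^{1,Q'}_{\loc}$, with $Q'$ as large as we please. So $G$ preserves null sets, and $\rho\ne0$ almost everywhere. For compact $K$ we obtain $\int_K|\rho|^{-Q}\le C\int_{F(K)}(\det DG)^{1+Q/2}<\infty$.
\end{proof}

\section{Construction of charts}\label{charts}

\begin{prop}\label{P1}
There are $\eta,\ep>0$, depending only on $n$, such that if $\|\mu\|_\infty\le\ep$ and $\mu$ is $\eta$-compatible in $B_3$, then there is a chart on $B_{1/4}$ satisfying \eqref{unif}.
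\end{prop}

We need three lemmas. The first one produces local corrections.

\begin{lemma}\label{local}
Given $N\ge1$, let $\eta$ be small, depending on $n$ and $N$. Suppose that $\|\mu\|_\infty\le\eta$ and that $\mu$ is $\eta$-compatible in $B_3$. If $x\in B_2$, $r\le1/4$ and $u\in W^{1,P}(B(x,r))$, then there is a function $v$ with $v(x)=0$ and
\begin{align*}
\|\nabla v\|_{L^P(B(x,r^2))}&\le C\|Lu\|_{L^P(B(x,r))},\\
\|L(u-v)\|_{L^P(B(x,r^2))}&\le r^N\|Lu\|_{L^P(B(x,r))}.
\end{align*}
The constant $C$ does not depend on $N$.
\end{lemma}

\begin{proof}
Let $B=B(x,r/4)$. Apply Lemma \ref{dbar}(b) to $a=Lu$ on $2B$, and use \eqref{comp}. Since $L(u-v)=a-\db v+\mu\,\partial v$, we obtain $v$ with
$$
\|\nabla v\|_{L^P(B)}\le C\|Lu\|_{L^P(4B)},\qquad\|L(u-v)\|_{L^P(B)}\le C\eta\|Lu\|_{L^P(4B)}.
$$
Choose $\eta$ with $C\eta\le4^{-2N}$. Repeat the step with $u-v$ on $B$, and so on, $m$ times in all, where $4^{-m-1}<r\le4^{-m}$. The norms of the corrections decay geometrically, and $4^{-2Nm}\le r^N$. Add the corrections and subtract a constant.
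\end{proof}

The second lemma shows that an approximate chart is injective above a certain scale. We renormalize by a matrix at each scale, in the spirit of the transformation theorem of Cheeger and Naber \cite{CN}.

\begin{lemma}\label{inj}
There are $\kappa\in(0,1/10)$ and $C_0$, depending only on $n$, with the following property. Let $\|\mu\|_\infty\le\kappa$, $F\in W^{1,P}(B(x,1);\C^n)$ and $|F-z|\le\kappa$. Suppose that
\begin{equation}\label{graded}
\|LF\|_{L^P(B(x,t))}\le\kappa t^2\qquad\text{for }t_0\le t\le1 .
\end{equation}
Then $|x-y|\le C_0|F(x)-F(y)|^{1/2}+t_0$ for all $y\in B(x,1)$.
\end{lemma}

\begin{proof}
We may take $x=0$. Small constants $\theta$, $\lambda$, $\kappa$ will be chosen in this order. We claim that whenever $\theta^i\ge t_0$ there is a complex matrix $A_i$, with $\|A_i\|\le2^i$, such that
$$
G_i(z)=\theta^{-i}A_i\big(F(\theta^iz)-F(0)\big)\qquad\text{satisfies}\qquad|G_i-z|\le\lambda\ \text{ on }B_1 .
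$$
For $i=0$ take the identity. Assume the claim for $i$. For the rescaled coefficient,
$$
\|LG_i\|_{L^P(B_1)}\le2^i\theta^{-i/2}\kappa\,\theta^{2i}\le\kappa .
$$
Lemma \ref{higher} bounds $\nabla G_i$ in $L^P(B_{1/2})$, so $\|\db G_i\|_{L^P(B_{1/2})}\le C\kappa$. By Lemma \ref{dbar}(b) there is a holomorphic map $H$ with $|G_i-H|\le C\kappa$ on $B_{1/4}$. Thus $|H-z|\le2\lambda$ there. Let $A=H'(0)$. Cauchy's estimates give $\|A-I\|\le C\lambda\le1/2$ and
$$
|H(z)-H(0)-Az|\le C\lambda|z|^2,\qquad|z|\le1/8 .
$$
With $A_{i+1}=A^{-1}A_i$ we get $|G_{i+1}-z|\le C\lambda\theta+C\kappa/\theta\le\lambda$. This proves the claim.

If $|y|\ge t_0$, choose $i$ with $\theta^{i+1}\le|y|<\theta^i$. We may assume $\lambda\le\theta/2$, and then $|G_i(\theta^{-i}y)|\ge\theta/2$. Hence $|F(y)-F(0)|\ge2^{-i-1}\theta^{i+1}\ge\theta|y|^2/2$.
\end{proof}

Call a map $F:\C^n\to\C^n$ \emph{admissible} if $F-z$ is supported in $B_2$ and $\|F-z\|_{W^{1,P}}\le\kappa'$. Here $\kappa'=\kappa'(n)$ is so small that $|F-z|\le\kappa$, and that $|F(x)-F(y)|\le2|x-y|^{1/2}$ for $|x-y|\le1$. An admissible map has degree one, so it is onto. Put
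$$
D(t)=\{z:|F(z)|<t\}.
$$
The next lemma is the main step.

\begin{lemma}\label{newton}
There are $N\ge6$ and $r_0>0$, depending only on $n$, with the following property. Let $\mu$ be as in Lemma \ref{local}. Let $r\le r_0$ and $1/2\le t\le1$, and put $e=r^N$, $\delta=r^{1/3}$. Suppose that $F$ is admissible, that $\|LF\|_{L^P(D(t))}\le e$, and that
\begin{equation}\label{weakinj}
|x-y|\le C_0|F(x)-F(y)|^{1/2}+e^{1/3}
\end{equation}
whenever $x\in D(t-\delta)$ and $|F(x)-F(y)|\le1/2$. Then there is a map $F'$ such that $F'-F$ is supported in $B_2$ and
$$
\|F'-F\|_{W^{1,P}}\le r^{N/2},\qquad\|LF'\|_{L^P(D(t-4\delta))}\le r\,e .
$$
\end{lemma}

\begin{proof}
Throughout, $r$ is small and $N>56n$. We write $A\preceq A'$ if $A\le r^{-b}A'$ for an exponent $b$ which depends on $n$ but not on $N$. Put $s=r^5$ and $\tau=r^{28}$.

\emph{Local corrections.} Let $\{w_i\}$ be a maximal $s$-separated subset of $\overline B_{t-2\delta}$, and let $W_i=B(w_i,3s)$. These balls have bounded overlap, and their number is $\preceq1$. Take nonnegative $\chi_i\in\mathcal C_c^\infty(W_i)$ with $|\nabla\chi_i|\le C/s$ and $\sum\chi_i=1$ near $\overline B_{t-2\delta}$. Choose $x_i$ with $F(x_i)=w_i$. Since $2r^{1/2}<\delta$, we have $B(x_i,r)\subset D(t)$. Lemma \ref{local} gives $\C^n$-valued maps $v_i$ on $B(x_i,r^2)$ with
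\begin{equation}\label{vi}
\|v_i\|_\infty+\|\nabla v_i\|_P\le Ce,\qquad\|L(F-v_i)\|_P\le Ce^2 .
\end{equation}
By \eqref{weakinj}, the whole preimage $F^{-1}(B(w_i,4s))$ lies in $B(x_i,r^2/2)$.

\emph{Transfer to the image.} Let $\phi_\tau\ge0$ be a standard mollifier supported in $B_\tau$, and define
$$
V_i(w)=\int\phi_\tau(w-F(z))\,v_i(z)\det DF(z)\,dz,\qquad w\in W_i .
$$
These maps are smooth, and $\|V_i\|_{\mathcal C^2(W_i)}\preceq e$. We claim that
\begin{align}
|V_i\circ F-v_i|&\le C\tau^{1/4}e&&\text{on }F^{-1}(W_i),\label{claim1}\\
|\db V_i-\db V_j|&\preceq e^2&&\text{on }W_i\cap W_j.\label{claim2}
\end{align}
Since $F$ has degree one, $\int\phi_\tau(w-F)\det DF=1$. By \eqref{jac},
$$
\int\phi_\tau(w-F)\,|\det DF|\le1+C\tau^{-2n}e\le2 .
$$
If $F(x)\in W_i$ and $|F(z)-F(x)|\le\tau$, then $|z-x|\le C\tau^{1/2}$ by \eqref{weakinj}. So $|v_i(z)-v_i(x)|\le C\tau^{1/4}e$ by \eqref{morrey}, and \eqref{claim1} follows.

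Now let $u$ be a component of $v_i-v_j$. By \eqref{vi}, $\|\nabla u\|_P\le Ce$ and $\|Lu\|_P\le Ce^2$ on its domain. Differentiate under the integral sign, and apply \eqref{stokes} with the forms $\gamma_l$ and then \eqref{wedge}. The corresponding component of $\db(V_i-V_j)(w)$ is at most
$$
C\int\phi_\tau(w-F)\big(|Lu||\nabla F|+|\nabla u||LF|\big)|\nabla F|^{2n-2}\le C\tau^{-2n}e^2 .
$$
This is \eqref{claim2}.

\emph{Gluing.} On $\overline B_{t-2\delta}$ set $\nu=\sum\chi_i\,\db V_i$. Then $\|\nu\|_{\mathcal C^1}\preceq e$. At points of $W_j$ we have
$$
\nu-\db V_j=\sum_i\chi_i\,\db(V_i-V_j),\qquad\db\nu=\sum_i\db\chi_i\wedge\db(V_i-V_j),
$$
and both are $\preceq e^2$. Lemma \ref{dbar}(a) gives a map $g$ with
\begin{equation}\label{g}
\|g\|_{\mathcal C^1(B_{t-3\delta})}\preceq e,\qquad|\db(V_j-g)|\preceq e^2\quad\text{on }W_j\cap B_{t-3\delta}.
\end{equation}
Take $\zeta\in\mathcal C_c^\infty(B_{t-3\delta})$, equal to $1$ on $B_{t-4\delta}$, with $|\nabla\zeta|\le C/\delta$. Define
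$$
F'=F-\zeta(F)\Big(g(F)+\sum_i\chi_i(F)\big(v_i-V_i(F)\big)\Big).
$$
Then $\|F'-F\|_{W^{1,P}}\preceq e$. On $D(t-4\delta)$,
$$
LF'=\sum_i\chi_i(F)\Big(L(F-v_i)+L\big((V_i-g)\circ F\big)\Big)-\sum_i\big(v_i-V_i(F)\big)L(\chi_i\circ F).
$$
For $h\in\mathcal C^1$ the chain rule gives
$$
|L(h\circ F)|\le C|\nabla h(F)||LF|+C|\db h(F)||\nabla F| .
$$
So, by \eqref{vi} and \eqref{g}, the $L^P$ norm of the first sum is $\preceq e^2$. By \eqref{claim1} and the bounded overlap, that of the second is at most $Cs^{-1}\tau^{1/4}e=Cr^2e$. It remains to take $N$ large and then $r_0$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Fix $N$ as in Lemma \ref{newton} and $\eta$ as in Lemma \ref{local}, and let $\ep\le\min(\eta,\kappa)$. We may assume $\mu\ne0$. Put $r_m=2^{-m}$ and $\delta_m=r_m^{1/3}$. Let $m_0$ be the largest integer with $\|Lz\|_{L^P(B_3)}\le r_{m_0}^N$. It is as large as we wish if $\ep$ is small. Put $t_{m_0}=1$ and $t_{m+1}=t_m-5\delta_m$, so that $t_m\ge3/4$.

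Starting from $F_{m_0}=z$, we construct admissible maps $F_m$ such that
\begin{equation}\label{ind}
\|LF_m\|_{L^P(D_m)}\le r_m^N,\qquad\|F_{m+1}-F_m\|_{W^{1,P}}\le r_m^{N/2},
\end{equation}
where $D_m=\{|F_m|<t_m\}$. Suppose that the maps up to $F_m$ have been found. Write $D_j'=\{|F_j|<t_j-\delta_j\}$. For $j<m$ we have $|F_{j+1}-F_j|\le\delta_j$, and so
\begin{equation}\label{nest}
D_{j+1}\subset\{|F_j|<t_j-4\delta_j\}\subset D_j' .
\end{equation}
Let $x\in D_m'$. Then $B(x,r_j)\subset D_j$ for $m_0\le j\le m$, and \eqref{ind} gives
$$
\|LF_m\|_{L^P(B(x,r_j))}\le Cr_j^{N/2},\qquad\|LF_m\|_{L^P(B_3)}\le Cr_{m_0}^{N/2}.
$$
These bounds give \eqref{graded} for $r_m\le t\le1$. For $r_m^{N/3}\le t\le r_m$, the left side of \eqref{graded} is at most $r_m^N\le\kappa t^2$. Also, $|F_m(x)-F_m(y)|\le1/2$ implies $|x-y|<1$. So Lemma \ref{inj} gives \eqref{weakinj} for $F_m$, and Lemma \ref{newton} produces $F_{m+1}$. This map is admissible, because $\sum_{j\ge m_0}r_j^{N/2}$ is small. The inclusion \eqref{nest} now holds for $j=m$, and $r_m^{N+1}\le r_{m+1}^N$. This completes the induction.

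The maps $F_m$ converge to a map $F$ with $\|F-z\|_{W^{1,P}}\le Cr_{m_0}^{N/2}\le C\|\mu\|_\infty^{1/2}$. Every $D_m'$ contains $B_{1/4}$. Hence $LF=0$ on that ball, and \eqref{weakinj} gives the second inequality of \eqref{unif} in the limit.
\end{proof}

\section{The Frobenius condition}\label{secfrob}

In this section $\Omega=\rho\,\Omega_\mu$ satisfies $d\Omega=\beta\wedge\Omega$, with $\rho\in L^2$ and $\beta\in L^p$, $p>2n$. Rescaling a ball of radius $r$ to $B_1$ multiplies $\|\beta\|_p$ by $r^{1-2n/p}$.

For a test function $\phi$ and a smooth closed $(n-1)$-form $\gamma$ we have
$$
\int(d\phi+\phi\beta)\wedge\Omega\wedge\gamma=0 .
$$
Regard the $L_j$ as vector fields. Every $1$-form $\xi$ equals $\sum\xi(L_j)\,d\bar z^j$ modulo the $\alpha^l$. Taking $\gamma=\bigwedge_{l\ne j}d\bar z^l$ we get
\begin{equation}\label{rho}
\db_j\rho=\sum_l\partial_l(\mu_j^l\rho)+\beta(L_j)\rho .
\end{equation}
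Taking $\gamma=du\wedge\bigwedge_{l\ne i,j}d\bar z^l$, with $u$ smooth, we get
\begin{equation}\label{Y}
\dv(\rho Y)=\rho\,\beta(Y),\qquad\text{where }Y=(L_ju)L_i-(L_iu)L_j .
\end{equation}

For a ball $B$ let $\rho_B$ be the mean of $\rho$ on $B$, and set
$$
m(B)^2=\frac1{|B|}\int_B|\rho|^2,\qquad o(B)^2=\frac1{|B|}\int_B|\rho-\rho_B|^2 .
$$

\begin{lemma}\label{decay}
If $\|\mu\|_\infty\le\lambda$ and $\|\beta\|_{L^p(B_1)}\le\lambda$, then for all balls $B\subset B_1$ and $\theta\le1/2$,
$$
o(\theta B)\le C_1\theta\,o(B)+C_1\theta^{-n}\lambda\,m(B),\qquad C_1=C_1(n,p).
$$
\end{lemma}

\begin{proof}
Rescale $B$ to $B_1$. Put
$$
w=4\sum_j\partial_j\Gamma*\Big(\sum_l\partial_l(\mu^l_j\rho\,1_B)+\beta(L_j)\rho\,1_B\Big).
$$
By \eqref{rho}, $\rho-w$ is harmonic in $B$. Since $\nabla\Gamma\in L^{p'}_{\loc}$, Plancherel's theorem and Young's inequality give $\|w\|_{L^2(B)}\le C\lambda\|\rho\|_{L^2(B)}$. Now use the interior gradient estimate for $\rho-w$.
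\end{proof}

\begin{prop}\label{P2}
There are $c_0=c_0(n)>0$ and $\lambda_0=\lambda_0(n,p)>0$ with the following property. If $\|\mu\|_\infty$, $\|\beta\|_{L^p(B_1)}$ and $\|\rho-1\|_{L^2(B_1)}$ are at most $\lambda\le\lambda_0$, then $\mu$ is $C\lambda$-compatible in $B_{c_0}$.
\end{prop}

\begin{proof}
\emph{Oscillation of $\rho$.} Fix $\theta$ with $C_1\theta\le1/4$, and then a large constant $C_2$. The balls $B=B(x,1/2)$ with $|x|<1/2$ satisfy
\begin{equation}\label{good}
m(B)>0,\qquad o(B)\le C_2\lambda\,m(B).
\end{equation}
Suppose that a ball $B$ satisfies \eqref{good}. For $\theta\le t\le1$ and $\lambda_0$ small,
$$
o(tB)\le\theta^{-n}o(B),\qquad m(tB)\ge m(B)-2\theta^{-n}o(B)\ge m(B)/2 .
$$
By Lemma \ref{decay}, $o(\theta B)\le C_2\lambda\,m(B)/2$. So $\theta B$ satisfies \eqref{good} as well. By induction we obtain a condition of Gurov--Reshetnyak type:
\begin{equation}\label{GR}
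\rho_B\ne0,\quad o(B)\le C\lambda|\rho_B|\qquad\text{for }B=B(x,t),\ |x|<\tfrac12,\ 0<t\le\tfrac12 .
\end{equation}
In particular the zero set of $\rho$ has no density point in $B_{1/2}$, so $\rho\ne0$ almost everywhere there.

\emph{The logarithm.} The function $A(x,t)=\rho_{B(x,t)}$ is continuous and does not vanish on the convex set of parameters in \eqref{GR}. Let $S(x,t)$ be a continuous logarithm of $A$. For almost every $x$ the limit $\sigma(x)=\lim_{t\to0}S(x,t)$ exists, and $\rho=\exp\sigma$.

Let $Q_0$ be the cube inscribed in $B_{1/8}$. Given a subcube $Q$, let $B=B(x,t)$ be its circumscribed ball. By \eqref{GR} for $2B$, the inequality
$$
|A(y,t')/\rho_{2B}-1|\le C\lambda
$$
holds for $t'=t$ and all $y\in B$. By the maximal theorem, after enlarging $C$, it holds for all $t'\le t$ when $y\in B$ lies outside a set of measure $|Q|/4$. For such $y$, follow $S$ from $(x,t)$ to $(y,t)$ and then to $(y,0)$. This gives $|\sigma(y)-S(x,t)|\le C\lambda$.

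The theorem of John and Str\"omberg \cite{St} says that a function which, on each subcube, is within $a$ of a constant outside a quarter of that subcube has BMO norm at most $Ca$. Hence $\|\sigma\|_{\mathrm{BMO}(Q_0)}\le C\lambda$. Choose $c_0$ with $B_{c_0}\subset Q_0$.

\emph{Removal of the weight.} Let $4B\subset B_{c_0}$. Rescale $B$ to $B_1$, and multiply $\rho$ by a constant so that $\sigma$ has mean zero on $B_4$. After multiplying $\sigma$ by a cutoff, we have $\rho=\exp\sigma$ on $B_2$ and $\|\sigma\|_{\mathrm{BMO}(\C^n)}\le C\lambda$. Fix $q>P$ with $2/q+1/p<1/(2n)$. By the John--Nirenberg inequality,
\begin{equation}\label{JN}
\|\rho^{\pm1}-1\|_{L^q(B_2)}\le C\lambda .
\end{equation}
Let $T=\nabla\Delta^{-1}\dv$. For complex $\zeta$ with $|\zeta|<c/\lambda$, the weights $|\exp(-\zeta\sigma)|^P$ belong uniformly to the Muckenhoupt class $A_P$. So $\exp(-\zeta\sigma)\,T\exp(\zeta\sigma)$ is a bounded holomorphic family of operators on $L^P$, as in \cite{CRW}. The Schwarz lemma gives
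\begin{equation}\label{CRW}
\|\exp(-\sigma)\,T\exp(\sigma)-T\|_{L^P\to L^P}\le C\lambda .
\end{equation}

Let $u$ be smooth and let $Y$ be as in \eqref{Y}, so that $|Y|\le C|Lu|$. Normalize $\|Lu\|_{L^P(B_2)}=1$. Take $\chi\in\mathcal C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$. By \eqref{Y},
$$
T(\rho\chi Y)=g+h,\qquad g=\nabla\Gamma*\big(\chi\rho\,\beta(Y)\big),\quad h=\nabla\Gamma*\big(\rho\,d\chi(Y)\big).
$$
On $B_1$ we have $|h|\le C$ and $\dv h=0$. By \eqref{JN}, the choice of $q$, and the inequalities of H\"older and Young, $\|g/\rho\|_{L^P(B_1)}\le C\lambda$. Now $\dv Y=\dv E$ on $B_1$, where
$$
E=T(\chi Y)-h=\big(T(\chi Y)-\rho^{-1}T(\rho\chi Y)\big)+\rho^{-1}g+(\rho^{-1}-1)h .
$$
By \eqref{JN} and \eqref{CRW}, $\|E\|_{L^P(B_1)}\le C\lambda$. Finally,
$$
\db_iL_ju-\db_jL_iu=\dv Y+\sum_l\partial_l\big(\mu_i^lL_ju-\mu_j^lL_iu\big),
$$
and \eqref{comp} follows with constant $C\lambda$.
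\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{p12}

We take $\eta$ from Proposition \ref{P1}.

\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{P1} shows that (c) implies (a). If $F$ is a chart, then $dF^1\wedge\dots\wedge dF^n=(\det\partial F)\,\Omega_\mu$. By Lemma \ref{inverse}(b) this form is closed and satisfies \eqref{frob} with $\beta=0$. So (a) implies (b). Lemmas \ref{higher} and \ref{inverse} also give the last assertions of the theorem.

Assume (b) near a point, which we take to be the origin. After rescaling, \eqref{frob} holds on $B_1$ and $\|\beta\|_{L^p(B_1)}\le\ep$. Since $1/\rho\in L^p$, H\"older's inequality gives, for some $c>0$,
\begin{equation}\label{lower}
m(B_r)\ge\Big(\frac1{|B_r|}\int_{B_r}|\rho|^{-p}\Big)^{-1/p}\ge c\,r^{2n/p}.
\end{equation}
Fix $\theta\le1/2$ with $2C_1\theta<\theta^{2n/p}$. Let $\lambda$ be small and assume $\ep\le\theta^{n+1}\lambda$. Suppose that $o(B)>\lambda\,m(B)$ for all the balls $B=B_{\theta^j}$, $j\ge0$. Then Lemma \ref{decay} gives $o(\theta B)\le2C_1\theta\,o(B)$ for each of them. So $m(B_{\theta^j})=O((2C_1\theta)^j)$, which contradicts \eqref{lower}.

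Hence $o(B)\le\lambda\,m(B)$ for some ball $B$ centred at the origin. Rescale $B$ to $B_1$ and divide $\rho$ by $\rho_B$. By Proposition \ref{P2}, $\mu$ is $C\lambda$-compatible near the origin. For $\lambda=\lambda(n,p)$ small this is (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{P1}, it is enough to show that $\mu$ is $\eta$-compatible in $B_3$. By (c) and compactness, there is $r_*>0$ such that \eqref{comp} holds for all balls $B$ with $4B\subset B_3$ and radius at most $r_*$. We show that $r_*$ can be doubled.

Let $4B\subset B_3$, where $B$ has radius $r\le2r_*$, and let $y\in\overline B$. Then $\mu$ is $\eta$-compatible in $B(y,r)$. Rescale this ball to $B_3$. Proposition \ref{P1} gives a chart $F$ on $B_{1/4}$. For $\rho=\det\partial F$, the form $\rho\,\Omega_\mu$ is closed and $\|\rho-1\|_{L^2(B_{1/4})}\le C\ep^{1/2}$. By Proposition \ref{P2}, the inequality \eqref{comp} holds on $B(y,cr)$, for a small $c=c(n)$, with the better constant $C\ep^{1/2}$.

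Cover $\overline B$ by a bounded number of balls $B(y_i,cr/2)$. Take a partition of unity $\chi_i\in\mathcal C_c^\infty(B(y_i,cr))$ on $\overline B$ with $|\nabla\chi_i|\le C/r$. If $\db Lu=\dv E_i$ on $B(y_i,cr)$, then on $B$
$$
\db Lu=\dv\sum_i\big(\chi_iE_i-\nabla\Gamma*(\nabla\chi_i\cdot E_i)\big).
$$
So \eqref{comp} holds on $B$ with constant $C\ep^{1/2}$, which is at most $\eta$ for small $\ep$. After finitely many doublings we obtain \eqref{unif}.

Suppose now that coefficients in the class converge almost everywhere. By \eqref{unif}, a subsequence of their charts on a fixed ball converges uniformly and weakly in $W^{1,P}$. The limit is injective and solves the limiting equation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Near any point of $M$ there is a fixed coordinate ball on which $J$, and $J_i$ for large $i$, have coefficients of norm at most $\ep$. By Theorem \ref{T2}, after passing to a subsequence, there are charts $F_{i,a}$ of $J_i$ on finitely many fixed balls covering $M$ which converge uniformly to charts $F_a$ of $J$. So $(M,J)$ is a complex manifold.

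The transition maps are holomorphic, so they converge smoothly. Thus, for $\Psi_{i,a}=F_a^{-1}\circ F_{i,a}$, the maps $\Psi_{i,a}\circ\Psi_{i,b}^{-1}$ tend smoothly to the identity on compact subsets of the overlaps. Embed $(M,J)$ smoothly in a Euclidean space. Let $\pi$ be the nearest point projection and let $\chi_a$ be a smooth partition of unity on $(M,J)$ subordinate to the balls. Set
$$
\Phi_i=\pi\Big(\sum_a\chi_a(\Psi_{i,a})\Psi_{i,a}\Big).
$$
Then $\Phi_i\circ\Psi_{i,b}^{-1}$ tends smoothly to the identity on compact sets. So, for large $i$, $\Phi_i$ is a local diffeomorphism which is injective on balls of a fixed size and uniformly close to the identity. Hence it is a diffeomorphism. Since $\Psi_{i,b}$ carries $J_i$ to $J$, we get $(\Phi_i)_*J_i\to J$ smoothly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By Theorem \ref{T1} there are charts $F$, and both $F$ and $G=F^{-1}$ are in $W^{1,Q}_{\loc}$ for all $Q<\infty$. Approximating $\omega$ and $\Omega$ uniformly by smooth closed forms, we see that $G^*\omega$ and $G^*\Omega$ are closed. So $G^*\Omega=h\,dw^1\wedge\dots\wedge dw^n$ with $h$ holomorphic. The function $|h|^{-2}\approx(\det DF)\circ G$ is locally integrable, so $h$ has no zeros.

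Locally $G^*\omega=i\partial\db u$, where $u$ is plurisubharmonic, belongs to all $W^{2,Q}$, and satisfies $\det(u_{j\bar l})=c|h|^2$. When the right side is smooth and positive, a $W^{2,Q}$ solution with $Q>n(n-1)$ has locally bounded Laplacian \cite{BD}. It is therefore of class $\mathcal C^{2,s}$ \cite{Wa}, and then smooth by Schauder theory.
\end{proof}

\section{Proof of Theorems \ref{T3} and \ref{T4}}\label{p34}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose linear coordinates centred at a given point with $\mu(0)=0$. The first assertion follows from Theorem \ref{T1}, and by Lemma \ref{higher} all solutions are in $W^{1,Q}_{\loc}$ for every $Q<\infty$.

Let $J$ be locally in $X=A^s_{p,q}$. Then so is $\mu$, which is a smooth function of $J$. We use two standard facts (see \cite[Chapter 4]{RS} and \cite{CMO}). For $0<t\le s$, multiplication is bounded from $X\times A^t_{p,q}$ to $A^t_{p,q}$, and $\Be$ is bounded on $A^t_{p,q}$.

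We may cut off $\mu$ away from the origin. Fix $\chi\in\mathcal C^\infty_c(B_2)$ equal to $1$ on $B_1$, and put $\mu_r=\chi\,\mu(r\,\cdot)$. Then $\|\mu_r\|_X\to0$ as $r\to0$. Indeed, the high frequency part of $\mu(r\,\cdot)$ has norm $O(r^{s-2n/p})$, and its low frequency part tends to $\mu(0)=0$ locally with all derivatives.

Let $u$ be a rescaled solution and $\varphi\in\mathcal C_c^\infty(B_1)$. Then
$$
(I-\mu_r\Be)\,\db(\varphi u)=u\,L\varphi .
$$
For given $t\le s$ and small $r$, the Neumann series converges both in $L^2$ and in $A^t_{p,q}$. So if $u$ is locally in $A^t_{p,q}$, then so is $\nabla u$. We start with $t<1$ and reach $t=s$ in finitely many steps. For $X=\mathcal C^s$ a single step in $\mathcal C^s\cap L^2$ suffices.

In all cases the coefficient $\mu\circ G$ in \eqref{inv} is H\"older continuous. The same argument, applied to that real linear system, shows that the inverse $G$ of a chart is $\mathcal C^1$.
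\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Here constants may depend on $k$ and $R$. Suppose first that $\mu$ has $W^{1,P}$ charts. By Lemma \ref{inverse}(a) they make $\C^n$ a complex manifold $M$, which is standard for $|z|>R$. The boundary of $B_{R+1}\subset M$ is connected and strictly pseudoconvex. By the theorem of Kohn and Rossi \cite{KR}, smooth CR functions on such a boundary extend holomorphically to the interior. We thus obtain a holomorphic map $F:M\to\C^n$ with $F=z$ for $|z|>R$.

The form $h=\db F$ satisfies $(I-\mu\Be)h=\mu$. This gives the formula for $F$ and a bound for $F-z$ in $W^{1,2}$.

Let $u+iv$ be a component of $F$, and put $\zeta=\partial(u+iv)$. As vectors of $\C^n$,
$$
\nabla u=\bar\zeta+\mu\zeta,\qquad-i\nabla v=\bar\zeta-\mu\zeta ,
$$
and the second field is divergence free. So $\dv(A\nabla u)=0$, where $A(x)$ is the real linear map $\bar\zeta+\mu\zeta\mapsto\bar\zeta-\mu\zeta$. The scalar product of these two vectors is at least $(1-k^2)|\zeta|^2$. Hence $A$ is bounded and uniformly elliptic, and the De Giorgi--Nash theorem gives the H\"older bound for $F$.

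The critical set of $F$ is a compact analytic subset of $M$, so its image $S$ is finite. Over $\C^n\setminus S$ the proper map $F$ is a covering of degree one. Its inverse $G$ satisfies \eqref{inv} and is the identity for $|w|>R$.

Fix a unit vector $a$. For almost every $w$, the map $g(\lambda)=G(w+\lambda a)$ is in $W^{1,2}_{\loc}(\C;\C^n)$, and $|g_{\bar\lambda}|\le k|g_\lambda|$. Write $g_{\bar\lambda}=\nu g_\lambda$, where the matrix $\nu$ has norm at most $k$ and vanishes outside a disc of radius $R$. Then $(I-\nu B)g_{\bar\lambda}=\nu a$, where $B$ is the planar Beurling transform. By interpolation, $k\|B\|_{L^q(\C;\C^n)}<1$ for some $q=q(n,k)>2$. So $g_{\bar\lambda}$ and $g_\lambda-a$ are bounded in $L^q$, and $g$ satisfies a uniform H\"older condition on bounded sets.

As $a$ is arbitrary, $G$ satisfies the same condition, and it extends continuously across $S$. The identity $G\circ F=z$ holds outside the proper analytic set $F^{-1}(S)$, and hence everywhere. Thus $F$ is a homeomorphism.

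All these bounds depend only on $n$, $k$ and $R$. So the conclusions pass to almost everywhere limits, by the Arzel\`a--Ascoli theorem and weak compactness in $W^{1,2}$.
\end{proof}

\textbf{Remark.} Theorem \ref{T1} fails for general bounded structures when $n\ge3$. Consider Brieskorn's singularity \cite{Br}
$$
V=\{w\in\C^4:\ w_0^3+w_1^2+w_2^2+w_3^2=0\}.
$$
It is normal, and its link is a homotopy $5$-sphere, hence the image of a diffeomorphism $\phi$ defined on $S^5$. The positive reals act on $V$ with weights $(2,3,3,3)$. The Poincar\'e residue $\Omega_V$ is a nonvanishing holomorphic $3$-form on $V\setminus\{0\}$ of weight $5$.

Define a homeomorphism $\Phi:\R^6\to V$ by $\Phi(r\xi)=r^{3/5}\cdot\phi(\xi)$ for $|\xi|=1$. Let $J$ and $\Omega$ be the pullbacks of the complex structure and of $\Omega_V$. Their coefficients are smooth off the origin and homogeneous of degree zero. So $J$, $|\Omega|$ and $|\Omega|^{-1}$ are bounded, and $d\Omega=0$ on $\R^6$.

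A chart $F$ near the origin would give a homeomorphism $F\circ\Phi^{-1}$ from a neighbourhood of $0$ in $V$ onto an open subset of $\C^3$, biholomorphic off one point. By normality it would be biholomorphic, which is impossible because $V$ is singular. For $n>3$ take the product with $\C^{n-3}$.

\end{document}
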